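\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\bone}{\beta_1^{(2)}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\Chi}{\mathbf 1}

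\title[The limits of commutative determination]{The limits of commutative determination\\
(With the first $L^2$-Betti numbers of the free group factors and the hyperfinite factor)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Normality of weights was recently shown to be commutatively determined. We prove that completeness of an operator algebra is not. Every free group factor has a proper norm dense $*$-subalgebra whose maximal abelian $*$-subalgebras are all von Neumann algebras. This answers a question of Behncke and Cuntz from 1977 and a question of Thom.

The subalgebra comes from a derivation, and to find it we compute the first $L^2$-Betti number of Connes and Shlyakhtenko, in its original definition with no continuity assumed. It is infinite for every free group factor. It is zero for the hyperfinite II$_1$ factor and for every McDuff factor. For II$_1$ factors with separable predual it takes no other values. The main tool for nonvanishing is a quantitative Sard theorem with constants exponential in the dimension, proved using symplectic volume. Vanishing rests on an approximate solution of overdetermined commutator equations.
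\end{abstract}

\maketitle

\section{Introduction and main theorems}\label{sec:intro}

A property is \emph{commutatively determined} if it can be checked on abelian subalgebras. Blecher and Labuschagne \cite{BL} proved this for sequential weak$^*$ continuity of states. The appendix to that paper and the paper of Blecher and Choi \cite{BC} prove it for normality of weights, which was Haagerup's Problem~1.11. Two older results are of the same kind. Cuntz \cite{Cu} showed that continuity of a seminorm on a $C^*$-algebra is commutatively determined. Pedersen \cite{Pe} showed that a concrete $C^*$-algebra is weakly closed if its maximal abelian $*$-subalgebras are.

Each of these theorems starts from a complete algebra. It is natural to ask whether completeness can itself be checked commutatively.

\begin{enumerate}[label=\textup{(Q\arabic*)}]
\item (Behncke and Cuntz \cite{BeCu}.) Let $\A$ be a dense $*$-subalgebra of a $C^*$-algebra $A$, and suppose that every maximal abelian $*$-subalgebra of $\A$ is norm closed. Is $\A=A$?
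\item (Thom \cite{ThMO}.) Let $\A$ be a weak$^*$ dense $*$-subalgebra of a von Neumann algebra $M$, and suppose that every maximal abelian $*$-subalgebra of $\A$ is weak$^*$ closed. Is $\A=M$?
\end{enumerate}
Behncke and Cuntz answered (Q1) positively for the compact operators and for a large class of $AW^*$-algebras. As noted in \cite{ThMO}, the answer to (Q2) is positive if $M$ has no type II$_1$ part. We show that both answers are negative in general. Below, $\F_n$ is the free group on $n$ generators, $2\le n\le\infty$.

\begin{theorem}[Failure of commutative determination]\label{thm:main}
Every countable subset of $L(\F_n)$ is contained in a $*$-subalgebra $\A$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\A$ is norm dense in $L(\F_n)$, and $\A\ne L(\F_n)$.
\item Every maximal abelian $*$-subalgebra of $\A$ is weak$^*$ closed.
\item $\A\cap C_r^*(\F_n)$ is a proper dense $*$-subalgebra of $C_r^*(\F_n)$, and its maximal abelian $*$-subalgebras are norm closed.
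\end{enumerate}
\end{theorem}

The proof leads to another problem of commutative determination. Let $M$ be a II$_1$ factor, and let $\U$ be the algebra of operators affiliated with $M\vt M^{\rm op}$. A \emph{derivation} will always mean a linear map $\delta:M\to\U$ with
\[
 \delta(xy)=(x\otimes1)\delta(y)+(1\otimes y^\circ)\delta(x).
\]
Here $y^\circ$ is $y$ viewed in $M^{\rm op}$, and no continuity is assumed. Put $\iota(x)=x\otimes1-1\otimes x^\circ$. The \emph{inner} derivations are the maps $x\mapsto\iota(x)\xi$ with $\xi\in\U$. Every derivation is inner on every abelian von Neumann subalgebra (Lemma~\ref{lem:abelian}). Must it be inner on $M$?

The obstruction is the first $L^2$-Betti number $\bone(M)$ of Connes and Shlyakhtenko \cite{CS}. By Thom \cite{Th}, it is the dimension of the space of derivations modulo the inner ones. For the group algebra $\C\F_n$ the corresponding number is $n-1$, and it was hoped that this value would survive the passage to $L(\F_n)$. Thom proved that the $L^2$-Betti numbers vanish for algebras with diffuse center, and he introduced a variant using only continuous derivations. After partial results in \cite{AK}, Popa and Vaes \cite{PV} proved that this variant of $\bone$ always vanishes. As far as we know, the original invariant had not been computed for any II$_1$ factor with separable predual, and no II$_1$ factor was known for which it is nonzero.

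We write $\cR$ for the hyperfinite II$_1$ factor and $\delta_0$ for Voiculescu's modified free entropy dimension.

\begin{theorem}[The first $L^2$-Betti number]\label{thm:betti}
Let $M$ be a {\rm II}$_1$ factor.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $M=L(\F_n)$ then $\bone(M)=\infty$. The same holds whenever $M$ is generated by a finite self-adjoint tuple $x$ with $\delta_0(x)>1$.
\item If $M\cong M\vt\cR$, for example if $M=\cR$, then every derivation is inner, and $\bone(M)=0$.
\item If $M$ has separable predual then $\bone(M)$ is $0$ or $\infty$. In the second case $M$ has a subalgebra with properties {\rm (i)} and {\rm (ii)} of Theorem~{\rm\ref{thm:main}}.
\end{enumerate}
\end{theorem}

Thus innerness of derivations is commutatively determined for $\cR$, but not for $L(\F_n)$.

The main step towards (i) is that every derivation from $\C\F_n$ into $\U$ extends to all of $L(\F_n)$. The only possible obstruction is a finite system of polynomial relations between the generators $x$ and other elements $y$ of the factor, whose linearization constrains $\delta(x)$ alone. Matrix approximations of $x$ would then be almost critical values of a projection. We use a form of Sard's theorem to show that there are too few of these.

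If only the relations among the $x_i$ themselves are counted, the resulting bound on $\delta_0(x)$ is due to Connes and Shlyakhtenko \cite{CS}, and Jung \cite{Ju2} gave a geometric approach to it. The new point is to allow arbitrary auxiliary elements $y$. Part (ii) is proved by an unrelated method, which uses nilpotent vector fields.

Section~\ref{sec:sard} contains the Sard theorem and uses no operator algebras. Section~\ref{sec:prelim} has the preliminaries on derivations, and Section~\ref{sec:entropy} proves the extension theorem. In Section~\ref{sec:proof} we prove Theorem~\ref{thm:main} and parts (i) and (iii) of Theorem~\ref{thm:betti}. Section~\ref{sec:mcduff} treats McDuff factors, and Section~\ref{sec:concl} lists what remains open.

\section{A Sard theorem in many variables}\label{sec:sard}

Quantitative Sard theorems for polynomials go back to Yomdin \cite{Yo}. From that theory we borrow the idea of selecting points by minimization and counting them by B\'ezout's theorem. We need constants that grow only exponentially with the number of variables. This is delicate, since the condition that many singular values of a Jacobian be small is described by polynomials of very high degree. We avoid describing it by recording a single conormal vector along with each critical value. These pairs form an almost Lagrangian set, whose volume can be estimated directly.

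Write $\mathsf v_a$ for the volume of the unit ball of $\R^a$.

\begin{theorem}\label{thm:sard}
Let $\Phi(x,w)$ be a real polynomial of degree at most $d\ge1$ on $\R^a\times\R^b$, and let $K,\eps>0$. For $x',\xi,x\in\R^a$ and $w\in\R^b$ put
\[
 u=(\xi,\,x,\,w),\qquad
 v=\bigl(x'-x,\ \nabla_x\Phi(x,w)-\xi,\ \nabla_w\Phi(x,w)\bigr).
\]
Let $\Lambda(K,\eps)$ be the set of $(x',\xi)\in\R^{2a}$ for which there are $x,w$ with $|u|\le K$ and $|v|\le\eps$. Then
\[
 \vol\Lambda(K,\eps)\le(288\,d^3)^{a+b}\,(K\eps)^a\,\mathsf v_a^2 .
\]
\end{theorem}

\begin{proof}
Regard $u$ and $v$ as polynomial maps from $\R^{3a+b}$ to $\R^{2a+b}$. The identity $d(d\Phi)=0$ says that
\[
 \sum_i dx_i\wedge d(\partial_{x_i}\Phi)+\sum_j dw_j\wedge d(\partial_{w_j}\Phi)=0 .
\]
It follows that
\begin{equation}\label{eq:symp}
 \sum_{i=1}^a d\xi_i\wedge dx_i'=\sum_{j=1}^{2a+b}du_j\wedge dv_j .
\end{equation}

Put $z=(x,w)$ and $f=|u|^2/K^2+|v|^2/\eps^2$. By the classical Sard theorem, the map $\nabla_zf:\R^{3a+b}\to\R^{a+b}$ has a regular value $\theta$ with $|\theta|\le1/K$. So $V=\{\nabla_zf=\theta\}$ is a smooth manifold of dimension $2a$. Let $V_0$ be the part of $V$ on which $|u|\le3K$ and $|v|\le3\eps$.

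Fix $(x',\xi)\in\Lambda(K,\eps)$. The function $z\mapsto f-\langle\theta,z\rangle$ tends to infinity with $z$, and it takes a value at most $3$. Since $|\langle\theta,z\rangle|\le\sqrt f$, at a minimum point we have $f-\sqrt f\le3$, so $f\le9$. This point lies in $V_0$. Hence $\Lambda(K,\eps)$ is contained in the projection of $V_0$ to the coordinates $(x',\xi)$. Taking the $a$th exterior power of \eqref{eq:symp} and dividing by $a!$, we get
\[
 \vol\Lambda(K,\eps)
 \le\int_{V_0}\Bigl|\bigwedge_{i=1}^a(d\xi_i\wedge dx_i')\Bigr|
 \le\sum_{|I|=a}\int_{V_0}\Bigl|\bigwedge_{j\in I}(du_j\wedge dv_j)\Bigr| .
\]
There are at most $2^{2a+b}$ sets $I$.

By the area formula, the term indexed by $I$ is the integral over $t\in\R^{2a}$ of the number of points of $V_0$ at which $(u_I,v_I)=t$. This number is zero outside a set of volume $(9K\eps)^a\mathsf v_a^2$. Almost every $t$ is a regular value of $(u_I,v_I)|_V$. For such $t$, the points being counted are nondegenerate solutions of the system
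\[
 \nabla_zf=\theta,\qquad (u_I,v_I)=t .
\]
This system has $3a+b$ equations of degree at most $2d$ in $3a+b$ unknowns. By B\'ezout's theorem it has at most $(2d)^{3a+b}$ nondegenerate solutions. Multiplying the three bounds gives the result.
\end{proof}

\section{Operator-algebraic preliminaries}\label{sec:prelim}

From now on $M$ is a II$_1$ factor. We write $\tau$ for the normalized trace of $M$ and of $M\vt M^{\rm op}$. The \emph{rank} $\rk x$ of an operator affiliated with either algebra is the trace of its left support, which equals the trace of its right support. Rank is subadditive and norm lower semicontinuous, and $\rk(xy)\le\min(\rk x,\rk y)$. A normal element is \emph{diffuse} if its spectral measure has no atoms. If $h\in M$ is diffuse then $\iota(h)$ has trivial kernel, so it is invertible in $\U$.

The ring $\U$ is von Neumann regular and self-injective \cite{Be}. Self-injectivity means that a homomorphism into $\U$ from a submodule of a $\U$-module extends to the whole module. Every $\U$-module has a dimension in $[0,\infty]$, namely the supremum of the dimensions of its finitely generated projective submodules, and dimension is additive on exact sequences \cite[Chapter 8]{Lu}. A finitely generated left submodule of $\U^n$ has the form $\U^np$ for a projection $p$, and its dimension is $(\Tr\otimes\tau)(p)$. So nonzero submodules of $\U^n$ have positive dimension. It follows that
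\begin{equation}\label{eq:dimzero}
 \dim X=0\quad\Longleftrightarrow\quad\Hom_\U(X,\U)=0
\end{equation}
for every left $\U$-module $X$.

\subsection{Kernels of derivations}

The observations in the first lemma are standard; compare \cite{Th}.

\begin{lemma}\label{lem:abelian}
Let $\delta$ be a derivation.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\rk\delta(x)\le2\rk x$ for all $x\in M$.
\item If $h$ is diffuse and $y$ commutes with $h$, then $\delta(y)=\iota(y)\iota(h)^{-1}\delta(h)$.
\item $\delta$ is inner on every abelian von Neumann subalgebra $D$, and $D\cap\ker\delta$ is weak$^*$ closed.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p$ is the left support of $x$ then $\delta(x)=(p\otimes1)\delta(x)+(1\otimes x^\circ)\delta(p)$. This gives (i).

Applying $\delta$ to $hy=yh$ gives $\iota(h)\delta(y)=\iota(y)\delta(h)$. Since $\iota(h)$ commutes with $\iota(y)$, (ii) follows.

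For (iii), choose a diffuse $h$ in a maximal abelian $*$-subalgebra of $M$ containing $D$. By (ii), $\delta=\iota(\cdot)\xi$ on $D$ for some $\xi\in\U$. If $p$ is the left support of $\xi$, then $D\cap\ker\delta=\{y\in D:\iota(y)p=0\}$, which is weak$^*$ closed.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $\delta$ be a derivation, and put $\A=\{x\in M:\delta(x)=\delta(x^*)=0\}$. Then $\A$ is a unital $*$-subalgebra which contains the weak$^*$ closure of each of its abelian $*$-subalgebras. If $\A$ is weak$^*$ dense in $M$ then it is norm dense.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:abelian}(iii). By Lemma~\ref{lem:abelian}(i), $\A$ is also closed in $M$ for the metric $\rk(x-y)$.

Suppose that $\A$ is weak$^*$ dense, and hence $\|\cdot\|_2$-dense. We claim that if $\rk r\le t$ and $t>0$, then $r$ is a $\|\cdot\|_2$-limit of elements of $\A$ of rank at most $2t$. Given $\theta>0$, choose $y\in\A$ with $\|y-r\|_2^2\le t\theta^2$, and put $p=\Chi_{[\theta,\infty)}(|y|)\in\A$. Let $p'$ be the meet of $p$ with the kernel projection of $r$. Then
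\[
 \theta^2\tau(p')\le\|yp'\|_2^2=\|(y-r)p'\|_2^2\le t\theta^2,
\]
so $\tau(p)\le t+\tau(p')\le2t$. Also $\|yp-r\|_2\le\theta(1+\sqrt t)$. This proves the claim.

By spectral truncation, an element of small $\|\cdot\|_2$-norm is the sum of an element of small norm and an element of small rank. So given $x=r_0\in M$ and $\eps>0$, we can write inductively
\[
 r_{k-1}=y_k+e_k+r_k,\qquad y_k\in\A,\quad \rk y_k\le2^{2-k},\quad \|e_k\|\le2^{-k}\eps,\quad \rk r_k\le2^{-k}.
\]
Put $x'=x-\sum_ke_k$. For each $j$, the element $x'-\sum_{k\le j}y_k$ is the norm limit as $l\to\infty$ of $\sum_{j<k\le l}y_k+r_l$. Its rank is therefore at most $2^{2-j}$. Hence $x'\in\A$, and $\|x-x'\|\le\eps$.
\end{proof}

\subsection{The module of differentials}

Let $\Omega$ be the left $\U$-module generated by symbols $dx$, for $x\in M$, subject to the linearity of $d$ and the relations
\[
 d(xy)=(x\otimes1)\,dy+(1\otimes y^\circ)\,dx .
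\]
Derivations correspond to homomorphisms $\Omega\to\U$. The derivation $\iota$ gives a surjection $\Omega\to\U$, whose kernel is the first Hochschild homology of $M$ with coefficients in $\U$. The dimension of this kernel is $\bone(M)$; see \cite{CS,Th}. Thus
\begin{equation}\label{eq:betti}
 \bone(M)=\dim\Omega-1 .
\end{equation}
If $h$ is diffuse then $\U\,dh\cong\U$, so $\bone(M)=\dim(\Omega/\U\,dh)$. Every derivation differs by an inner derivation from one that vanishes at $h$, and an inner derivation that vanishes at $h$ is zero. By \eqref{eq:dimzero}, $\bone(M)=0$ if and only if every derivation is inner.

For a monomial $P$ in noncommuting self-adjoint variables $t_i$, put $\partial_iP=\sum A\otimes B^\circ$, summed over the factorizations $P=At_iB$. Extend $\partial_i$ linearly. For a tuple $P=(P_1,\dots,P_r)$ of polynomials, the \emph{Jacobian} at $z$ is the matrix $J=(\partial_iP_j(z))_{j,i}$. If $z=(x,y)$ we write $J=(J_x,J_y)$.

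\begin{lemma}\label{lem:relations}
Let $x=(x_1,\dots,x_n)$ be self-adjoint elements of $M$, and let $T\in\U^n$ be a row. Then $\sum_iT_i\,dx_i=0$ if and only if there are a finite self-adjoint tuple $y$ in $M$, self-adjoint polynomials $P_1,\dots,P_r$ vanishing at $(x,y)$, and a row $\sigma\in\U^r$, such that
\[
 \sigma J_x=T,\qquad \sigma J_y=0 .
\]
\end{lemma}

\begin{proof}
The condition is sufficient because $dP_j(z)=\sum_i\partial_iP_j(z)\,dz_i$.

Conversely, the identity $\sum_iT_i\,dx_i=0$ is a consequence of finitely many defining relations of $\Omega$. Choose $y=(y_1,\dots,y_m)$ so that all elements of $M$ occurring in these lie in the unital algebra $B$ generated by $z=(x,y)$. Let $Q$ be the quotient of $\U^{n+m}$ by the submodule generated by the rows $\partial P(z)$ with $P(z)=0$. The map $B\to Q$ sending $p(z)$ to the class of $\partial p(z)$ is well defined, is linear, and satisfies the Leibniz rule. Hence $(T,0)$ is zero in $Q$. So it is a finite $\U$-linear combination of rows $\partial P(z)$ with $P(z)=0$. Finally, replace each $P$ by its real and imaginary parts.
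\end{proof}

\section{Free entropy and the extension of derivations}\label{sec:entropy}

Let $H_k$ be the space of self-adjoint $k\times k$ matrices, with the inner product given by the normalized trace $\tr$. We write $|\cdot|$ for the resulting Euclidean norm on tuples.

Let $x=(x_1,\dots,x_n)$ and $y=(y_1,\dots,y_m)$ be self-adjoint tuples in $M$, and let $\rho$ exceed the norms of their entries. A \emph{microstate} with parameters $(N,k,\gamma)$ is a tuple $(X,Y)\in H_k^{n+m}$ whose entries have operator norm at most $\rho$, and whose moments of degree at most $N$ are within $\gamma$ of those of $(x,y)$. Let $\Pi_\eps(N,k,\gamma)$ be the largest number of disjoint open $\eps$-balls in $H_k^n$ centered at the components $X$ of microstates. Put
\[
 \delta_0(x:y)=\sup_\rho\,\limsup_{\eps\to0}\ \frac1{|\log\eps|}\ \inf_{N,\gamma}\ \limsup_{k\to\infty}\ k^{-2}\log\Pi_\eps(N,k,\gamma).
\]
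This is Jung's packing formula \cite{Ju1} for Voiculescu's free entropy dimension of $x$ in the presence of $y$ \cite{Vo}. When $y$ is empty it is $\delta_0(x)$. It never exceeds $n$.

\begin{theorem}[Entropy inequality]\label{thm:entropy}
For self-adjoint $x_1,\dots,x_n\in M$,
\[
 \dim(\U\,dx_1+\dots+\U\,dx_n)\ \ge\ \inf_y\,\delta_0(x:y),
\]
where $y$ runs over the finite self-adjoint tuples in $M$.
\end{theorem}

\begin{proof}
Let $\mathcal K=\{T\in\U^n:\sum_iT_i\,dx_i=0\}$. The left side is $n-\dim\mathcal K$. So it suffices, given $0\le\kappa<\dim\mathcal K$, to find $y$ with $\delta_0(x:y)\le n-\kappa$.

Choose a finitely generated submodule of $\mathcal K$ of dimension greater than $\kappa$. Apply Lemma~\ref{lem:relations} to its generators, and concatenate the resulting tuples and polynomials. We obtain $y=(y_1,\dots,y_m)$ and self-adjoint $P=(P_1,\dots,P_r)$ with $P(x,y)=0$, such that the module $\{\sigma J_x:\sigma J_y=0\}$ has dimension greater than $\kappa$. This module is $\U^rqJ_x$, where $q$ is the kernel projection of $J_yJ_y^*$. Hence there is $c>0$ with
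\begin{equation}\label{eq:c}
 (\Tr\otimes\tau)\bigl(\Chi_{(c^2,\infty)}(J_x^*qJ_x)\bigr)>\kappa .
\end{equation}
Fix $\rho$ and $0<\eps<1$. The constants $K,C_1,C_2,C_3$ below will not depend on $\eps$ or $k$.

\smallskip
\emph{Passage to matrices.} Choose a continuous $f:[0,\infty)\to[0,1]$ with $f(0)=1$ and $f=0$ on $[\eps^2,\infty)$. Put $G=f(J_yJ_y^*)J_x$. Then $G^*G\ge J_x^*qJ_x$, so \eqref{eq:c} holds with $G^*G$ in place of $J_x^*qJ_x$. Thus there is a continuous function $0\le\psi\le\Chi_{(c^2,\infty)}$ with $(\Tr\otimes\tau)\psi(G^*G)>\kappa$.

For $Z=(X,Y)\in H_k^{n+m}$, let $J(Z)=(J_x(Z),J_y(Z))$ be the derivative at $Z$ of the map $P:H_k^{n+m}\to H_k^r$. Its complexification is the Jacobian of $P$ at $Z$, with $A\otimes B^\circ$ acting on $M_k$ by $\zeta\mapsto A\zeta B$. The trace of the latter operator is $k^2\tr(A)\tr(B)$. Put
\[
 G(Z)=f(J_y(Z)J_y(Z)^*)J_x(Z).
\]
The operators $J(Z)$ are bounded uniformly over all microstates. Approximating $f$ and $\psi$ by polynomials, we can therefore choose $N$ and $\gamma$ so that every microstate $Z$ with parameters $(N,k,\gamma)$, for every $k$, satisfies
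\[
 |P(Z)|\le\eps,\qquad \Tr\psi(G(Z)^*G(Z))>\kappa k^2 .
\]
In particular the spectral subspace $L_Z\subseteq H_k^n$ of $G(Z)^*G(Z)$ for $(c^2,\infty)$ has dimension greater than $\kappa k^2$.

If $\lambda\in L_Z$ and $|\lambda|\le1$, then $\lambda=G(Z)^*s$ for some $s$ with $|s|\le1/c$. The vector $S=f(J_y(Z)J_y(Z)^*)s\in H_k^r$ then satisfies
\begin{equation}\label{eq:S}
 J_x(Z)^*S=\lambda,\qquad |S|\le1/c,\qquad |J_y(Z)^*S|\le\eps/c .
\end{equation}

\smallskip
\emph{Counting.} We apply Theorem~\ref{thm:sard} with $a=nk^2$, $b=(m+r)k^2$, $w=(Y,S)$, and
\[
 \Phi(X,w)=\langle S,P(X,Y)\rangle .
\]
The degree of $\Phi$ is bounded independently of $k$, and
\[
 \nabla_X\Phi=J_x(Z)^*S,\qquad \nabla_w\Phi=\bigl(J_y(Z)^*S,\ P(Z)\bigr).
\]
For a microstate $Z=(X,Y)$, let $E_Z$ be the set of pairs $(X',\lambda+\mu)$ with
\[
 |X'-X|<\eps,\qquad \lambda\in L_Z,\ |\lambda|\le1,\qquad \mu\in L_Z^\perp,\ |\mu|\le\eps .
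\]
By \eqref{eq:S}, $E_Z\subseteq\Lambda(K,C_1\eps)$, where $K=2+\rho\sqrt{n+m}+1/c$ and $C_1=3+1/c$. If $l=\dim L_Z$ then $\mathsf v_l\mathsf v_{a-l}\ge\mathsf v_a$, and so
\[
 \vol E_Z=\eps^{2a-l}\,\mathsf v_a\mathsf v_l\mathsf v_{a-l}\ge\eps^{2a-\kappa k^2}\mathsf v_a^2 .
\]
Microstates with disjoint $\eps$-balls about their components $X$ have disjoint sets $E_Z$. Theorem~\ref{thm:sard} now gives
\[
 \Pi_\eps(N,k,\gamma)\,\eps^{2a-\kappa k^2}\le C_2^{k^2}\eps^a .
\]
That is, $k^{-2}\log\Pi_\eps(N,k,\gamma)\le(n-\kappa)|\log\eps|+C_3$ for all $k$. Hence $\delta_0(x:y)\le n-\kappa$.
\end{proof}

We recall two standard lower bounds \cite{Vo}, with the reasons for them. First,
\begin{equation}\label{eq:gen}
 \delta_0(x:y)\ge\delta_0(x)\qquad\text{if $x$ generates $M$}.
\end{equation}
Indeed each $y_j$ can be approximated in $\|\cdot\|_2$ by $g(p_j(x))$, where $p_j$ is a self-adjoint polynomial and $g$ is the truncation of the identity function to $[-\|y_j\|,\|y_j\|]$. So every sufficiently good microstate $X$ for $x$ extends to the microstate $(X,(g(p_j(X)))_j)$ for $(x,y)$.

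Second, let $M$ be generated by a finite or infinite free semicircular family $(s_i)$. Then
\begin{equation}\label{eq:semi}
 \delta_0(s_1,\dots,s_n:y)=n\qquad\text{for every }y.
\end{equation}
Indeed independent GUE matrices converge in distribution to $(s_i)$ in probability, and each has norm at most $3$ with probability tending to $1$ \cite{AGZ}. By the same approximation, the first $n$ of them extend to a microstate with probability at least $1/2$, once $k$ is large. A ball of radius $2\eps$ in $H_k^n$ has probability at most $(C\eps)^{nk^2}$, for a constant $C$. Hence $\Pi_\eps\ge\frac12(C\eps)^{-nk^2}$.

\begin{corollary}[Extension of derivations]\label{cor:extend}
Let $M=L(\F_n)$, and let $(u_i)$ be the free generators of $\F_n$. For every family $(\xi_i)$ in $\U$ there is a derivation on $M$ with $\delta(u_i)=\xi_i$ for all $i$.
\end{corollary}

\begin{proof}
Choose a semicircular generator $s_i$ of each $W^*(u_i)$. By Theorem~\ref{thm:entropy} and \eqref{eq:semi}, the module of linear relations among any finitely many of the $ds_i$ has dimension zero, so it is zero. Thus the $ds_i$ form a basis of a free submodule of $\Omega$. By self-injectivity there is a derivation with
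\[
 \delta(s_i)=\iota(s_i)\iota(u_i)^{-1}\xi_i\qquad\text{for all }i.
\]
By Lemma~\ref{lem:abelian}(ii), $\delta(u_i)=\xi_i$.
\end{proof}

\section{Proof that completeness is not commutatively determined}\label{sec:proof}

We next show that a discontinuous derivation cannot exist in isolation. Continuity refers to the norm topology of $M$ and the measure topology of $\U$. If $M$ has separable predual then $\U$ is a Polish topological ring.

\begin{proposition}\label{prop:auto}
Suppose that $M$ has separable predual, and that some derivation is discontinuous on a separable $C^*$-subalgebra $A$. Then for every countable $\cS\subseteq M$ there is a derivation which vanishes on $\cS$ but not on $A$.
\end{proposition}

\begin{proof}
We may assume that $\cS$ consists of self-adjoint elements. Suppose that every derivation vanishing on $\cS$ vanishes on $A$. We will show that every derivation $\delta$ is continuous on $A$.

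Let $\Omega_\cS$ be the submodule generated by $d\cS$. For $x\in A_{\rm sa}$ consider the left ideal
\[
 I_x=\{T\in\U:T\,dx\in\Omega_\cS\}.
\]
If $I_x\xi=0$, then $T\,dx+\omega\mapsto T\xi$ is a well defined homomorphism on $\U\,dx+\Omega_\cS$. It extends to $\Omega$, giving a derivation which vanishes on $\cS$ and takes the value $\xi$ at $x$. So $\xi=0$. Now $I_x$ contains the right supports of its elements, and its projections are directed upwards. By what was just shown, their supremum is $1$. Thus $I_x$ contains projections of trace arbitrarily close to $1$.

We claim that $(x,\xi)\in A_{\rm sa}\times\U$ lies in the graph of $\delta$ if and only if the following holds. For every $j\ge1$ there are a finite tuple $s$ from $\cS$, a finite self-adjoint tuple $y$ in $M$, polynomials $P_1,\dots,P_r$ vanishing at $(x,s,y)$, and a row $\sigma\in\U^r$, such that
\[
 \sigma J_y=0,\qquad \sigma J_x\text{ is a projection of trace}>1-1/j,\qquad \sigma J_x\xi+\sigma J_s\delta(s)=0 .
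\]
Here $\delta(s)$ is a column. Necessity follows from the last paragraph and Lemma~\ref{lem:relations}. Conversely, these conditions give $\sigma J_x(\xi-\delta(x))=0$, so that $\rk(\xi-\delta(x))\le1/j$ for all $j$.

Give $M$ the standard Borel structure that it inherits as a Borel subset of $L^2(M)$. Fix $j$, $s$, $r$, the length of $y$, and a bound for the degrees of the $P_i$. There are countably many such choices. For each of them, the conditions above are Borel in $x,\xi,y,\sigma$ and the coefficients of $P$. So the graph of $\delta|_{A_{\rm sa}}$ is analytic. A map between Polish spaces with analytic graph is Borel, and a Borel homomorphism between Polish groups is continuous \cite[14.12 and 9.10]{Ke}. Hence $\delta$ is continuous on $A$.
\end{proof}

Popa and Vaes \cite{PV} proved that every continuous derivation on a II$_1$ factor is inner. For free groups there is a short direct argument in the same spirit, which also locates the discontinuity in the reduced $C^*$-algebra.

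\begin{lemma}\label{lem:discont}
There is a derivation on $L(\F_n)$ which is discontinuous on $C_r^*(\F_n)$.
\end{lemma}

\begin{proof}
Let $u,v$ be two of the free generators. By Corollary~\ref{cor:extend} there is a derivation with $\delta(u)=0$ and $\delta(v)=1$. Put $w_L=(vu)(vu^2)\cdots(vu^L)$. Then
\[
 \delta(w_L)=\sum_{j=1}^Lg_j\otimes h_j^\circ,\qquad\text{where } g_j=(vu)\cdots(vu^{j-1})\text{ and }w_L=g_jvh_j .
\]
For $i<j$ the elements $g_i^{-1}g_j=(vu^i)\cdots(vu^{j-1})$ are distinct nontrivial positive words. So the elements $g_i^{-1}g_j$ with $i\ne j$ are all distinct and nontrivial. Hence $a=\delta(w_L)^*\delta(w_L)$ satisfies $\tau(a)=L$ and $\tau(a^2)=2L^2-L$. By the Paley--Zygmund inequality,
\[
 \tau\bigl(\Chi_{[L/2,\infty)}(a)\bigr)\ge\tfrac18 .
\]
Thus $L^{-1/2}w_L\to0$ in norm, but $\delta(L^{-1/2}w_L)$ does not tend to $0$ in measure.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}}]
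Let $\cS$ be the union of $\F_n$, the given countable set, and the adjoints of its elements. By Lemma~\ref{lem:discont} and Proposition~\ref{prop:auto}, some derivation $\delta$ vanishes on $\cS$ but not on $C_r^*(\F_n)$. Define $\A$ as in Lemma~\ref{lem:kernel}. It contains $\cS$, and hence $\C\F_n$, but it does not contain $C_r^*(\F_n)$. By Lemma~\ref{lem:kernel} it is norm dense in $L(\F_n)$, which gives (i).

The weak$^*$ closure of an abelian $*$-subalgebra of $\A$ is abelian and lies in $\A$. So a maximal one equals its weak$^*$ closure, which gives (ii). In the same way, the norm closure of an abelian $*$-subalgebra of $\A\cap C_r^*(\F_n)$ lies in $\A\cap C_r^*(\F_n)$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:betti}(i)} and {\rm(iii)}]
Let $M$ have separable predual, and suppose that $\bone(M)\ne0$. Then there is a derivation which is not inner. By \cite{PV} it is discontinuous on $M$, and hence on some separable $C^*$-subalgebra. By Proposition~\ref{prop:auto}, every countable subset of $M$ is annihilated by a nonzero derivation.

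If $\dim\Omega$ were finite, there would be a countable $\cS$ with $\dim\Omega_\cS=\dim\Omega$. Then $\dim(\Omega/\Omega_\cS)=0$, and by \eqref{eq:dimzero} no nonzero derivation could vanish on $\cS$. So $\bone(M)=\infty$. Taking $\cS$ to be self-adjoint and weak$^*$ dense, Lemma~\ref{lem:kernel} gives the required subalgebra. This proves (iii).

If $M$ is generated by a finite tuple $x$ with $\delta_0(x)>1$, then $\dim\Omega>1$ by Theorem~\ref{thm:entropy} and \eqref{eq:gen}. The same holds for $M=L(\F_n)$ by \eqref{eq:semi}. Now (i) follows from \eqref{eq:betti} and (iii).
\end{proof}

For $L(\F_n)$, Lemma~\ref{lem:discont} can replace the appeal to \cite{PV} in the last proof.

\section{The McDuff case}\label{sec:mcduff}

We will show that in a McDuff factor any finite number of elements can be written, up to small rank, as commutators $[B_l,\alpha]$ with a single $\alpha$ and with the $B_l$ in $\cR$. The model is the relation $[d/dt,t]=1$, which holds up to an error of rank one on the polynomials of degree at most $d$.

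Call matrices $B_1,\dots,B_L$ \emph{jointly nilpotent} if all sufficiently long products of them vanish. Equivalently, they are all strictly upper triangular in some basis.

\begin{lemma}\label{lem:nilpotent}
Let $E$ be a full matrix algebra, let $B_1,\dots,B_L\in E$ be jointly nilpotent, and let $\eta>0$. There are a full matrix algebra $F$, elements $b_1,\dots,b_L\in F$ of norm at most $\eta$, a projection $q\in F$ of normalized trace at most $\eta$, and a linear map $T:E^L\to E\otimes F$, with the following properties. The elements $B_l'=B_l\otimes1+1\otimes b_l$ are jointly nilpotent, and
\[
 \bigl([B_l',T(y)]-y_l\otimes1\bigr)\bigl(1\otimes(1-q)\bigr)=0,
 \qquad y\in E^L,\ 1\le l\le L .
\]
\end{lemma}

\begin{proof}
Write $E=M_k$. Let $V$ be the space of linear maps $E^L\to E$, and let $\pi_l\in V$ be the $l$th coordinate map. Let $b_l$ be the derivation of the polynomial algebra $\C[V]$ given by the affine vector field
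\[
 v\longmapsto\pi_l-(\ad B_l)\circ v .
\]
For $y\in E^L$, let $\widetilde T(y)$ be the operator on $\C^k\otimes\C[V]$ of multiplication by the $E$-valued function $v\mapsto v(y)$. Then $[1\otimes b_l,\widetilde T(y)]$ is multiplication by $v\mapsto y_l-[B_l,v(y)]$. Hence
\begin{equation}\label{eq:weyl}
 [B_l\otimes1+1\otimes b_l,\widetilde T(y)]=y_l\otimes1 .
\end{equation}

Let $W_d\subseteq\C[V]$ be the polynomials of degree at most $d$. Each $W_d$ is invariant under the $b_l$. The operators $\ad B_l$ are jointly nilpotent, and the $b_l$ annihilate the constants. So the $b_l$ are jointly nilpotent on $W_1$, and by the Leibniz rule on every $W_d$. Since
\[
 \frac{\dim W_{d-1}}{\dim W_d}=\frac d{d+\dim V},
\]
we can fix $d$ for which this ratio is at least $1-\eta$.

Take a basis of $W_d$ in which the $b_l$ are strictly upper triangular. After rescaling the basis vectors and declaring them orthonormal, we have $\|b_l\|\le\eta$ for all $l$. Let $F$ be the algebra of operators on $W_d$, and let $q$ be the projection onto $W_{d-1}^\perp$. Put $T(y)=\widetilde T(y)(1\otimes(1-q))$, which maps $\C^k\otimes W_d$ into itself. The subspace $\C^k\otimes W_{d-1}$ is invariant under $B_l'$, so \eqref{eq:weyl} holds on it with $T$ in place of $\widetilde T$.

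Finally, each term in the expansion of a long product of the $B_l'$ contains a long product of the $B_l$ or a long product of the $b_l$. So the $B_l'$ are jointly nilpotent.
\end{proof}

\begin{proposition}\label{prop:commutator}
Let $M=M_0\vt\cR$ for a {\rm II}$_1$ factor $M_0$. Given $x_1,\dots,x_L\in M$ and $\eta>0$, there are $B_1,\dots,B_L\in1\otimes\cR$ and $\alpha\in M$ with
\[
 \rk\bigl(x_l-[B_l,\alpha]\bigr)\le\eta,\qquad 1\le l\le L .
\]
\end{proposition}

\begin{proof}
Start with $E_1=\C$ and the zero tuple, and apply Lemma~\ref{lem:nilpotent} repeatedly. At step $n$ use the tolerance $2^{-n-1}\eta$. We obtain $F_n$, $b_l^{(n)}$, $q_n$ and $T_n:E_n^L\to E_{n+1}$, where $E_{n+1}=E_n\otimes F_n$. The tuple produced at step $n$ is $(b_l^{(1)}+\dots+b_l^{(n)})_l$.

Choose $t_n\ge1$ such that
\[
 \|(\mathrm{id}\otimes T_n)(y)\|_2\le t_n\max_l\|y_l\|_2
\]
for every tracial von Neumann algebra $Q$ and all $y\in(Q\otimes E_n)^L$. This is possible because $L^2(Q\otimes E_n)$ is a Hilbert space tensor product. So far nothing depends on the $x_l$.

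Write $\cR$ as an infinite tensor product of matrix algebras in which every size occurs infinitely often. Choose positions $j_1<j_2<\cdots$ with two properties. The factor in position $j_n$ is isomorphic to $F_n$. Each $x_l$ is within $2^{-n}/t_{n+1}$, in $\|\cdot\|_2$, of the tensor product of $M_0$ with the factors before position $j_n$. Identify $F_n$ with the factor in position $j_n$, and let $Q$ be the tensor product of $M_0$ with all the unused factors.

Let $x_l^{(n)}$ be the conditional expectation of $x_l$ onto $Q\otimes E_n$, and put $x_l^{(0)}=0$. Then $\|x_l-x_l^{(n)}\|_2\le2^{-n}/t_{n+1}$ for $n\ge1$. Define
\[
 y_l^{(n)}=x_l^{(n)}-x_l^{(n-1)}\in Q\otimes E_n,\qquad
 \alpha_n=(\mathrm{id}\otimes T_n)(y^{(n)})\in Q\otimes E_{n+1}.
\]
For $n\ge2$ we have $\|y_l^{(n)}\|_2\le\|x_l-x_l^{(n-1)}\|_2$, so $\|\alpha_n\|_2\le2^{1-n}$. Hence $\alpha'=\sum_n\alpha_n$ converges in $L^2(M)$. Also $B_l=\sum_nb_l^{(n)}$ converges in norm in $1\otimes\cR$.

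Since $b_l^{(j)}$ commutes with $\alpha_n$ for $j>n$, Lemma~\ref{lem:nilpotent} gives
\[
 \bigl([B_l,\alpha_n]-y_l^{(n)}\bigr)(1-q_n)=0 .
\]
Put $q=\bigvee_nq_n$, so that $\tau(q)\le\eta/2$. Multiplying on the right by $1-q$ and summing over $n$, we get $([B_l,\alpha']-x_l)(1-q)=0$. By spectral truncation there is $\alpha\in M$ with $\rk(\alpha-\alpha')\le\eta/4$. This $\alpha$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:betti}(ii)}]
Write $M=M_0\vt\cR$ with $M_0$ a II$_1$ factor, and let $\delta$ be a derivation. After subtracting an inner derivation we may assume that $\delta(h)=0$ for some diffuse $h\in M_0$. By Lemma~\ref{lem:abelian}(ii), $\delta$ vanishes on $\cR$. We show that $\delta=0$.

Let $x\in M$ and $k\ge2$. Write $\cR=M_k\otimes\cR_1$ and
\[
 x=\sum_{i,j}e_{ij}\otimes x_{ij},\qquad x_{ij}\in M_0\vt\cR_1 .
\]
Apply Proposition~\ref{prop:commutator} in $M_0\vt\cR_1$ to the $k^2$ elements $x_{ij}$, with $\eta=k^{-3}$. We obtain $B_{ij}\in\cR_1$, and an element $\alpha$ commuting with $M_k$. With $B=\sum_{i,j}e_{ij}\otimes B_{ij}\in\cR$ we have $\rk(x-[B,\alpha])\le1/k$.

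Since $\delta$ vanishes on $M_k$ and $\alpha$ commutes with $e_{ii}$, we have $\iota(e_{ii})\delta(\alpha)=0$. Multiplying by $e_{ii}\otimes1$ and summing over $i$ gives
\[
 \delta(\alpha)=\Bigl(\sum_ie_{ii}\otimes e_{ii}^\circ\Bigr)\delta(\alpha).
\]
The projection in parentheses has trace $1/k$. As $\delta(B)=0$, the element $\delta([B,\alpha])=\iota(B)\delta(\alpha)$ has rank at most $1/k$. By Lemma~\ref{lem:abelian}(i), $\rk\delta(x)\le3/k$. Since $k$ is arbitrary, $\delta(x)=0$.
\end{proof}

\section{Conclusions}\label{sec:concl}

Normality of a weight can be read off from the abelian subalgebras of a von Neumann algebra. Completeness of the algebra cannot. A proper subalgebra of a free group factor can be norm dense and closed under every limit taken along commuting self-adjoint elements. Likewise a derivation into $\U$ is inner on every abelian von Neumann subalgebra, but need not be continuous on the whole algebra. The first $L^2$-Betti number measures this last failure, and it is a nontrivial invariant of II$_1$ factors. It does not recover the first $L^2$-Betti number of a group, and it takes the same value on all the free group factors.

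Some questions remain. Thom also asked (Q2) specifically for the hyperfinite II$_1$ factor, and we have not settled that case. Theorem~\ref{thm:betti}(ii) shows that a counterexample there cannot be obtained from a derivation as above. We do not know $\bone(M)$ for general factors with property $\Gamma$, with property (T), or with a Cartan subalgebra. Nor have we computed the higher $L^2$-Betti numbers of $\cR$ or of $L(\F_n)$.

\end{document}
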